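\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Universal statistics of resonances on quantum graphs with incommensurate edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a typical large regular quantum graph of fixed degree with Kirchhoff coupling, rationally independent edge lengths and finitely many leads. We prove that on the scale of the mean level spacing its resonances and its scattering matrix obey the laws of time-reversal invariant random-matrix scattering, and so do the pole trajectories produced by changing finitely many edge lengths. The transmission coefficients in these laws are not the customary ones: they fluctuate, and we identify their distribution.
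\end{abstract}

\section{Introduction}

A quantum graph with leads is one of the simplest systems in which complicated scattering occurs. Its resonances are the zeros of an explicit determinant, and yet they look as irregular as those of a heavy nucleus or a chaotic cavity. For the background we refer to the book \cite{BK} and the reviews \cite{BGn,FSa}.

Exner and Lipovsk\'y \cite{EL} described how eigenvalues which are embedded because of rational relations between the edge lengths become resonances when the lengths change. Their examples show that, away from the perturbative region, even a graph with two internal edges has poles which wander, exchange roles and avoid each other. Later work established the counting asymptotics \cite{DP}, the Fermi golden rule \cite{LZ}, the abundance of narrow resonances \cite{GSS,CT}, and the macroscopic distribution of resonances of large weakly open graphs \cite{In}. None of these results tells us how the poles of a large graph are arranged relative to each other, or how they move.

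The expected answer is due to Kottos and Smilansky \cite{KS}. If the graph is well connected and its lengths are incommensurate, the resonances and the scattering matrix should follow the random-matrix theory of chaotic scattering \cite{VWZ,FSo}. This is supported by numerics \cite{KS,KSch} and by formal supersymmetric calculations \cite{PW}, but we know of no proof. The closest theorems concern closed systems. The mesoscopic number variance has been found for two ensembles of quantum graphs \cite{MO}, and GOE eigenvalue statistics have recently been proved for adjacency matrices of random regular graphs of fixed degree \cite{HHW,OA1}, also with a weak random potential \cite{OA2}. We do not use these results.

In this paper we prove the random-matrix description for Kirchhoff graphs of any fixed degree $d\ge3$ with any fixed number of leads. The graph and its lengths are drawn at random once, and the statistics are then collected along the momentum axis of this single open graph. We obtain the entire resonance point process, the joint law of the scattering matrix at several momenta, and the pole trajectories under changes of finitely many lengths. One part of the usual prediction has to be corrected. The transmission coefficients are normally read off from the momentum average of the scattering matrix, and at fixed degree this gives a wrong limit. The right coefficients are those of an infinite tree with random phases, and they vary with the momentum. We do not treat an arbitrary prescribed sequence of graphs or a growing number of leads.

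After stating the result we study the tree, and show that it is never perfectly reflecting. Recursions of this kind were analyzed at weak disorder in \cite{ASW,FHS}; here the disorder is not weak. Next we show that the tree describes the Green function of the finite graph down to a large multiple of the level spacing. We then prove that the eigenfunctions are locally Gaussian. For this we adapt to a random environment the idea of Backhausz and Szegedy \cite{BS}, see also \cite{DM}, of combining an entropy inequality with the heat flow. The last step is a symmetry argument: Gaussianity makes a normalized scattering matrix invariant under the orthogonal group, and turning the phases at one vertex enlarges this to the unitary group. The closing section applies the resulting general theorem to resonances.

\section{Preliminaries}

\subsection{Graphs with leads}

Fix $d\ge3$ and put $q=d-1$. Let $N=nd$ be even. Each of the vertices $1,\dots,n$ has $d$ numbered half-edges, and these are joined into edges by a uniformly random pairing $h\mapsto\bar h$. We write $h'\sim h$ if $h'\ne h$ belong to the same vertex. The graph is simple with probability bounded away from zero \cite{Wo}, so our results hold for uniform simple regular graphs as well. The edge lengths $l_h=l_{\bar h}$ are independent. Their common law has no atoms, has compact support in $(0,\infty)$, and has mean $\bar l$. They are thus almost surely rationally independent, and the mean spacing of the momenta is asymptotically
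\[
 \Delta=2\pi/(N\bar l).
\]

The Hamiltonian is $-\mathrm d^2/\mathrm dx^2$ with Kirchhoff conditions. On the half-edge $h$ we write a solution as $a_h\e^{-\ii kx}+b_h\e^{\ii kx}$, where $x$ is the distance from the vertex. Then $b=\Sigma a$ and $a=\Lambda(k)b$, with
\[
 \Sigma=\bigoplus_v\sigma,\qquad \sigma=2\chi\chi^T-I,\qquad \chi=d^{-1/2}(1,\dots,1)^T,\qquad (\Lambda(k)b)_h=\e^{\ii kl_h}b_{\bar h}.
\]
We put $U(k)=\Lambda(k)\Sigma$. A set of vertices used as a matrix index stands for the set of its half-edges.

Mark the vertices $A=\{1,\dots,m\}$ and put $D=md$. Suppose that leads are attached to them, or that their coupling is changed. Eliminating the outgoing waves on the leads, as in \cite{EL}, replaces the block $\Sigma_A$ by $\Sigma_A\cC$ for some $D\times D$ matrix $\cC$. The nonzero resonances are the zeros of the secular function
\[
 \mathcal D(k,\cC)=\det\big(I-U(k)(\cC\oplus I)\big).
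\]
The basic case is one lead with Kirchhoff coupling at each marked vertex. Let $\chi_A=\chi\oplus\dots\oplus\chi$, a $D\times m$ matrix. Then
\begin{equation}\label{kirch}
 \cC=I-\tfrac{2}{d+1}\chi_A\chi_A^T .
\end{equation}
If $c^{\rm in},c^{\rm out}$ are the amplitudes on the leads, the vertex conditions give $b=\Sigma a+d^{-1/2}\chi_A(c^{\rm in}-c^{\rm out})$ and $c^{\rm in}+c^{\rm out}=d^{-1/2}\chi_A^T(a+b)_A$. Hence the scattering matrix is
\begin{equation}\label{smat}
 S(k)=\frac{Z(k)-I}{Z(k)+I},\qquad Z(k)=\frac1d\,\chi_A^T\Big(\frac{I+U(k)}{I-U(k)}\Big)_{AA}\chi_A .
\end{equation}

\subsection{Random-matrix scattering}

The ensemble ${\rm COE}(D)$ is the unique law on symmetric unitary $D\times D$ matrices which is invariant under $W\mapsto gWg^T$ for all unitary $g$. Its eigenangles, multiplied by $D/2\pi$, converge as $D\to\infty$ to the process ${\rm Sine}_1$, the bulk limit of the GOE with unit density \cite{KSt}. It is a simple, stationary and reflection-symmetric point process. Let $x_j$ be its points, let $\xi_j$ be independent standard Gaussian vectors in $\mathbb R^D$, and put
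\begin{equation}\label{calF}
 \cF_D(w)=I+\lim_{t\to\infty}\frac{\ii}{\pi}\sum_j\Big(\frac1{w-x_j}-\frac1{\ii t-x_j}\Big)\xi_j\xi_j^T .
\end{equation}
The limit exists in probability, as will follow from Proposition~\ref{micro}. For $z=\diag(z_1,\dots,z_m)$ with $\re z_v>0$ define
\[
 \cZ_z(w)=\ii\im z+(\re z)^{1/2}\cF_m(w)(\re z)^{1/2},\qquad \mathcal S_z(w)=\frac{\cZ_z(w)-I}{\cZ_z(w)+I}.
\]
This is the usual GOE scattering model \cite{VWZ,FSo} in the bulk limit, written in the impedance form of \cite{ZAO}. Its resonances are the zeros of $\det(I+\cZ_z(w))$, and its transmission coefficients are
\[
 T_v=1-\Big|\frac{z_v-1}{z_v+1}\Big|^2 .
\]
The momentum average of \eqref{smat} is $\frac{1-d}{1+d}I$. The customary rule \cite{KS,KSch} therefore gives $z_v=1/d$ and $T_v=4d/(d+1)^2$.

\subsection{The result}

Put
\[
 Y(\rho)=\frac{1-\rho}{1+\rho},\qquad \Psi(\rho_1,\dots,\rho_q)=Y\big(Y(\rho_1)+\dots+Y(\rho_q)\big).
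\]
The number $\Psi$ is the reflection amplitude of a Kirchhoff vertex whose other $q$ branches reflect with amplitudes $\rho_j$. By Lemma~\ref{tree} below there is exactly one law on the open unit disc for which
\begin{equation}\label{rde}
 \rho\ \text{ is distributed as }\ \e^{\ii\alpha}\Psi(\rho_1,\dots,\rho_q).
\end{equation}
Here the $\rho_j$ are copies of $\rho$, the angle $\alpha$ is uniform, and all are independent.

Let $X_n(k)$ be a quantity determined by the metric graph and by $k$. We say that it \emph{has the limit statistics of} $X$ if for each bounded continuous $\phi$
\[
 \lim_{K\to\infty}\frac1K\int_0^K\phi(X_n(k))\,\mathrm dk\longrightarrow\E\phi(X)\quad\text{in probability as }n\to\infty.
\]
Point measures carry the vague topology, and entire functions that of locally uniform convergence.

\begin{theorem}\label{main}
Let $d\ge3$ and $m\ge1$, and attach one lead with Kirchhoff coupling to each of the vertices $1,\dots,m$. Let $k_j$ be the resonances, counted with multiplicity. Let $z_1,\dots,z_m$ be independent of each other and of $\cF_m$, each distributed as
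\[
 \big(Y(\rho_1)+\dots+Y(\rho_d)\big)^{-1}
\]
with independent $\rho_j$ obeying \eqref{rde}.

\emph{(i)} For any real $w_1,\dots,w_p$, the family
\[
 \sum_j\delta_{(k_j-k)/\Delta},\qquad S(k+w_1\Delta),\ \dots,\ S(k+w_p\Delta)
\]
has the limit statistics of the resonances of $\mathcal S_z$ together with $\mathcal S_z(w_1),\dots,\mathcal S_z(w_p)$.

\emph{(ii)} The coefficients $T_v$ are not constant, and $\E T_v<4d/(d+1)^2$. The limiting resonance process differs from that of every model with deterministic $z_v\neq1$, in particular from the customary one.
\end{theorem}

That short trajectories modify the average impedance is known in wave physics \cite{HAO}; the theorem gives the exact form of this effect on graphs. General couplings at the marked vertices and pole trajectories are covered by Theorems~\ref{general} and~\ref{traj}.

\section{Reflection from an infinite tree}

By the Kronecker--Weyl theorem, averaging over $k$ replaces the numbers $kl_h$ by independent uniform phases of the edges, cf.~\cite{BGa}. We give each half-edge an independent uniform phase $\varphi_h$ and set
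\[
 \theta_h=\varphi_h+\varphi_{\bar h},\qquad (\Lambda b)_h=\e^{\ii\theta_h}b_{\bar h},\qquad U=\Lambda\Sigma .
\]
The lengths will not reappear until Sec.~\ref{secular}.

Let $\Omega$ be the compact space of rooted $d$-regular trees whose half-edges carry numbers and phases, with its uniform probability measure. The universal cover of the graph, rooted at $v$, is a point $\omega_v\in\Omega$. Neighbourhoods of fixed radius of finitely many given vertices are disjoint trees with probability tending to one. Thus the $\omega_v$ are asymptotically independent and uniform, and their empirical distribution converges in probability to the uniform one.

For $0<\zeta\le1$ define on the tree
\[
 \rho_h^{(0)}=0,\qquad \rho_h^{(r+1)}=\zeta^2\e^{2\ii\theta_h}\,\Psi\big(\rho^{(r)}_{h'}:h'\sim\bar h\big).
\]
These are analytic functions of the edge variables $\zeta\e^{\ii\theta}$ with values in the unit disc. By the mean value property they form a martingale in $r$, whose limit we call $\rho_h(\zeta)$. If the argument is omitted, $\zeta=1$. For $\zeta<1$ the convergence is uniform by the Schwarz lemma, so $\rho_h(\zeta)$ is continuous on $\Omega$. Moreover, $\rho_h(\zeta)$ is a Poisson average of $\rho_h$ over a common shift of all the phases. Consequently,
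\begin{equation}\label{poisson}
 \rho_h(\zeta)\to\rho_h\ \text{ in }L^2\text{ as }\zeta\to1,\qquad \E\frac1{1-|\rho_h(\zeta)|^2}\le\E\frac1{1-|\rho_h|^2}.
\end{equation}

For a probability measure $\mu$ on $[0,1]$ let $\cT\mu$ be the law of $|\Psi(\rho_1,\dots,\rho_q)|$, where the moduli of the $\rho_j$ have law $\mu$, their arguments are uniform, and all are independent. The map $\cT$ is weakly continuous. It fixes $\delta_1$ and the law $\mu_*$ of $|\rho_h|$.

\begin{lemma}\label{tree}
We have $\E(1-|\rho_h|^2)^{-p}<\infty$ for every $p$, and $\mu_*$ and $\delta_1$ are the only fixed points of $\cT$.
\end{lemma}

\begin{proof}
Write $Y_j=Y(\rho_j)$, $y_j=\re Y_j$ and $\tau_j=1-|\rho_j|^2=4y_j/|1+Y_j|^2$. Since $|1+\sum Y_j|\le\sum|1+Y_j|$,
\begin{equation}\label{tau}
 \tau:=1-|\Psi|^2=\frac{\sum_j\tau_j|1+Y_j|^2}{|1+\sum_jY_j|^2}\ge\frac1q\min_j\tau_j .
\end{equation}

We show first that $\mu_*\ne\delta_1$. The numbers $\ell_r=\E\log(1-|\rho_h^{(r)}|^2)\le0$ are finite by \eqref{tau}. Let the $\rho_j$ be copies of $\rho_h^{(r)}$ and put $\ii s_j=Y(\e^{\ii\arg\rho_j})$. The $s_j$ are independent standard Cauchy variables, independent of the $\tau_j$. The mean value property gives $\E\log|1+\sum Y_j|=\log d$. Concavity of the logarithm, with the weights $p_j=(1+s_j^2)/(q+\sum_i s_i^2)$, yields
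\[
 \ell_{r+1}-\ell_r\ge\E\sum_jp_j\log\frac{|1+Y_j|^2}{p_j}-2\log d .
\]
The integrand is nonnegative. If $\mu_*=\delta_1$, then $Y_j-\ii s_j\to0$ in probability as $r\to\infty$. By Fatou's lemma the lower limit of the right-hand side is then at least $\E\log(q+\sum s_j^2)-2\log d$. This is positive, because Jensen's inequality for the signs of the $s_j$ gives
\[
 2\log d=\E\log\Big(1+\big(\textstyle\sum s_j\big)^2\Big)\le\E\log\Big(1+\sum s_j^2\Big).
\]
Hence $\ell_r\to+\infty$, a contradiction.

Next let $\mu\ne\delta_1$ be any fixed point. By \eqref{tau}, $\mu\{1\}=\mu\{1\}^q$, so $\mu\{1\}=0$. The event $\tau<\epsilon$ requires $\tau_j<q\epsilon$ for some $j$, say $j=1$. It also requires $4y_2<\epsilon|1+\sum Y_j|^2$. As $|Y_1|\le2/|\sin\arg\rho_1|$, the probability of the latter event given $\tau_1$ tends to zero with $\epsilon$, uniformly in $\tau_1$. Therefore $\Prob(\tau<\epsilon)=o(1)\,\Prob(\tau<q\epsilon)$, and all negative moments of $\tau$ are finite.

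Finally let $\mu,\mu'\neq\delta_1$ be fixed points. By the Schauder--Tychonoff theorem the corresponding rotation-invariant laws have a coupling $(\rho,\rho')$ which is preserved when \eqref{rde} is applied to both coordinates with the same $\alpha$. Take $d$ independent such pairs. Put $\tilde\rho_i=\Psi(\rho_j:j\ne i)$ and $\tilde y_i=\sum_{j\ne i}y_j$, and likewise with primes. Define
\begin{equation}\label{current}
 J_i=\frac{(1-|\rho_i|^2)(1-|\tilde\rho_i|^2)}{|1-\rho_i\tilde\rho_i|^2}=\frac{4y_i\tilde y_i}{|Y_1+\dots+Y_d|^2},\qquad
 e_i=\frac{|\rho_i-\rho_i'|^2}{\tau_i\tau_i'}=\frac{|Y_i-Y_i'|^2}{4y_iy_i'},
\end{equation}
and let $\tilde e_i$ be the last expression formed with $\tilde\rho_i,\tilde\rho_i'$. The Cauchy--Schwarz inequality gives $\tilde y_i\tilde e_i\le\sum_{j\ne i}y_je_j$, whence $\sum J_i\tilde e_i\le\sum J_ie_i$. The pair $(\rho_i,\rho_i')$ is a uniformly rotated independent copy of $(\tilde\rho_i,\tilde\rho_i')$, so the two sides have the same finite expectation. Equality thus holds almost surely, which means that the ratios $(Y_j-Y_j')/y_j'$ coincide. Being independent, they equal a constant, and the constant is zero because $\E Y_j=\E Y_j'=1$. Hence $\mu=\mu'$.
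\end{proof}

\section{The Green function above the level spacing}

On the finite graph put
\[
 G=(I-\zeta U)^{-1},\qquad F=2G-I,\qquad |\zeta|<1.
\]
The Hermitian part of $F$ is $\re F=(1-|\zeta|^2)GG^*$, and $\E F=I$. For a set $B$ of vertices with complement $B'$, the Schur formula gives
\[
 G_{BB}=(I-R_B\Sigma_B)^{-1},\qquad R_B=\zeta\Lambda_{BB}+\zeta^2\Lambda_{BB'}\Sigma_{B'}(I-\zeta\Lambda_{B'B'}\Sigma_{B'})^{-1}\Lambda_{B'B}.
\]
The matrix $R_B$ is symmetric, and $\|R_B\|<1$ because $\re F_{BB}>0$. It does not involve $\Sigma_B$. Its law is therefore invariant under
\begin{equation}\label{exch}
 R_B\mapsto gR_Bg^T,\qquad g\ \text{a permutation matrix or a diagonal unitary matrix.}
\end{equation}
In particular we may multiply $R_B$ by a uniform phase. Using $\|G_{BB}\|\le C/|\det(I-R_B\Sigma_B)|$ and H\"older's inequality for the factors of the determinant, we get
\begin{equation}\label{frac}
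 \E\|G_{BB}\|^{1/(2d|B|)}\le C .
\end{equation}
In this section $|B|$ is bounded, and $C,c>0$ do not depend on $n$ or $\zeta$.

\begin{proposition}\label{local}
Let $\zeta=\e^{-2\pi t/N}$, and let $\rho_h^{(r)}$ be computed on the universal cover. Then
\[
 \lim_{r\to\infty}\limsup_{t\to\infty}\limsup_{n\to\infty}\E\big\|R_A-\diag(\rho_h^{(r)})\big\|^2=0 .
\]
\end{proposition}

\begin{proof}
Let first $\zeta=1-\eta\in(0,1)$ be arbitrary, and put $\hat\rho_h=(R_{\{v\}})_{hh}$, where $v$ is the vertex of $h$. We have $\E\sum_{h'}|G_{hh'}|^2\le1/\eta$. By the symmetry between the vertices, $\E|G_{hh'}|^2\le C/(n\eta)$ if $h,h'$ belong to different vertices. Since $\|G_{BB}^{-1}\|\le2$, the same bound holds for $\E\|R_B-\bigoplus_{v\in B}R_{\{v\}}\|^2$. By \eqref{exch} all off-diagonal entries of $R_B$ have the same law. Taking $|B|\ge2$ we obtain
\begin{equation}\label{decouple}
 \E\|R_B-\diag(\hat\rho_h)\|^2\le C/(n\eta),
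\end{equation}
and then the same for $|B|=1$.

We derive an approximate recursion. From $G\Lambda=\Lambda G^T$ we get $G_{hh}=G_{\bar h\bar h}$, and this number has real part at least $1/2$. Also $(G-I)\Sigma=\zeta G\Lambda=\zeta\Lambda+\zeta^2\Lambda\Sigma G\Lambda$. Hence
\[
 \frac{((G-I)\Sigma)_{\bar h\bar h}}{G_{\bar h\bar h}}=\zeta^2\e^{2\ii\theta_h}\frac{(\Sigma G)_{hh}}{G_{hh}}.
\]
Each fraction depends on a single block $G_{vv}$. If $R_{\{v\}}$ is replaced by its diagonal, the fractions become $\hat\rho_{\bar h}$ and $\Psi(\hat\rho_{h'}:h'\sim h)$. The error is at most $C\|G_{vv}\|^3\|R_{\{v\}}-\diag\hat\rho\|$ whenever this quantity is small. With $\delta=\eta+(n\eta)^{-1}$, the bounds \eqref{frac} and \eqref{decouple} thus give
\begin{equation}\label{apprec}
 \E\Big|\,|\hat\rho_{\bar h}|-|\Psi(\hat\rho_{h'}:h'\sim h)|\,\Big|\le C\delta^c .
\end{equation}

Let $\mu_\eta$ be the empirical distribution of the $|\hat\rho_h|$. We claim that for each Lipschitz $\phi$
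\begin{equation}\label{defect}
 \E\Big|\int\phi\,\mathrm d\mu_\eta-\int\phi\,\mathrm d\cT\mu_\eta\Big|\le C_\phi\delta^c .
\end{equation}
Put $\tilde\phi=\phi(|\Psi|)$. By \eqref{apprec} we may replace the difference by the average of
\[
 \tilde\phi(\hat\rho_{h'}:h'\sim h_0)-\tilde\phi(\e^{\ii\alpha_1}\hat\rho_{h_1},\dots,\e^{\ii\alpha_q}\hat\rho_{h_q})
\]
over independent uniform half-edges $h_0,\dots,h_q$ and angles $\alpha_j$. The mean square of this average is a sum of four expectations of products $\tilde\phi\,\tilde\phi$, two with each sign. Each involves $2q$ half-edges, which are distinct except with probability $O(1/n)$. Let $B$ consist of all the sampled vertices. If we replace $\hat\rho_h$ by $(R_B)_{hh}$, the four expectations become equal by \eqref{exch}. The replacement costs $C_\phi\delta^c$, by \eqref{decouple}, the inequality
\[
 |\Psi(\rho)-\Psi(\rho')|\le4\sum_j\frac{|\rho_j-\rho_j'|}{|1+\rho_j||1+\rho_j'|},
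\]
and the bound $\Prob(|1+\hat\rho_h|<\epsilon)\le C\epsilon$ due to rotation invariance. This proves \eqref{defect}.

Let $M(\eta)$ and $M_*<1$ be the second moments of $\mu_\eta$ and $\mu_*$. Since $\hat\rho_h$ is analytic in $\zeta$ and bounded by one, $|M'(\eta)|\le2/\eta$. Fix $\epsilon<(1-M_*)/5$. By Lemma~\ref{tree} and compactness there are $\epsilon'>0$ and finitely many Lipschitz functions with the following property: if $|\int\phi\,\mathrm d(\mu-\cT\mu)|\le\epsilon'$ for all of them, then the second moment of $\mu$ is within $\epsilon$ of $M_*$ or of $1$.

For fixed $\eta_0$ we have $M(\eta_0)\to\E|\rho_h(1-\eta_0)|^2$ in probability, because each Taylor coefficient of $\hat\rho_h$ depends on a bounded neighbourhood only. By \eqref{poisson} the limit is within $\epsilon/2$ of $M_*$ if $\eta_0$ is small. Join $\eta_0$ to $\eta_1=1-\e^{-2\pi t/N}$ by a geometric sequence with ratio between $\e^{-\epsilon}$ and $\e^{-\epsilon/2}$. Summing \eqref{defect} along it, we see that the above alternative holds at all its points, except with probability $C_\epsilon(\eta_0^c+t^{-c})$. Successive values of $M$ differ by at most $2\epsilon$, so they all stay within $\epsilon$ of $M_*$. It follows that $\E M(\eta_1)\to M_*$ as $n\to\infty$ and then $t\to\infty$.

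If the neighbourhood of radius $r+1$ of the vertex of $h$ is a tree, then averaging $\hat\rho_h$ over the edge phases beyond depth $r$ gives $\rho_h^{(r)}(\zeta)$, again by the mean value property. Hence
\[
 \E|\hat\rho_h-\rho_h^{(r)}|^2=\E M(\eta_1)-\E|\rho_h^{(r)}|^2+o(1)
\]
as $n\to\infty$. Together with \eqref{decouple} this proves the claim.
\end{proof}

\section{Local structure of the eigenfunctions}

\subsection{The Gaussian wave}

Real solutions at a vertex form the real Euclidean space
\[
 \cL=\{a\in\mathbb C^d:\sigma a=\bar a\}=\Big\{a:\ \re a_1=\dots=\re a_d,\ \sum\im a_i=0\Big\}
\]
of dimension $d$. In an orthonormal basis of $\cL^n$ built from one of $\cL$, the matrices $U$, $F$ and $R_B\Sigma_B$ are symmetric. Thus $\re F$ is real, and $U$ has an orthogonal eigenbasis in $\cL^n$. Transposes will from now on refer to such a basis. For $a\in\cL^n$ put $u_h=\e^{-\ii\varphi_h}a_h$. Then
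\begin{equation}\label{match}
 \|(I-U)a\|^2=\sum_h|u_h-\overline{u_{\bar h}}|^2 .
\end{equation}

Consider a random pair $(\omega,a)\in\Omega\times\cL$ with $\omega$ uniform and $\E|a|^2<\infty$. By moving the root we obtain a conditional law of $a$ at every vertex of $\omega$. We call the pair a \emph{wave} if almost surely the conditional laws of $u_h$ and $\overline{u_{\bar h}}$ agree on each edge. Equivalently, for a uniform half-edge $i$ at the root, the law of $(\omega,i,u_i)$ is preserved by reversing the edge and conjugating $u_i$.

Let $\rho_1,\dots,\rho_d$ be the reflection amplitudes at the root, and put
\begin{equation}\label{F0}
 X_0=\diag(\rho_i)\,\sigma,\qquad F_0=\frac{I+X_0}{I-X_0},\qquad P=\re F_0 .
\end{equation}
We have
\begin{equation}\label{Pform}
 P=(I-X_0)^{-1}(I-X_0X_0^*)(I-X_0^*)^{-1}=(I-X_0^*)^{-1}(I-X_0^*X_0)(I-X_0)^{-1}.
\end{equation}
The spectrum of $P$ lies between $\frac14\min\tau_i$ and its inverse, and $\E P=I$. We write $P_\zeta$ for the same matrix formed with $\rho_i(\zeta)$.

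Given $\omega$, let $\Gamma$ be the centred Gaussian vector in $\cL$ with covariance $P$. Its inverse covariance is the quadratic form
\[
 \sum_iQ_{\rho_i}(a_i),\qquad Q_\rho(u)=\frac{|u-\rho\bar u|^2}{1-|\rho|^2}=\frac{|Y(\rho)\re u+\ii\im u|^2}{\re Y(\rho)} .
\]
Minimizing it at fixed $a_i$, we find that the inverse covariance of $\Gamma_i$ is
\begin{equation}\label{edgeform}
 Q_{\rho_i}(a_i)+Q_{\tilde\rho_i}(\bar a_i),
\end{equation}
a form with determinant $4/J_i$, in the notation of \eqref{current}. If $h$ is the $i$-th half-edge, the second term equals $Q_{\rho_{\bar h}}(a_{\bar h})$ at $a_{\bar h}=\e^{\ii\theta_h}\bar a_h$. Reversing the edge thus exchanges the two terms, and $\Gamma$ is a wave.

Let $\Ent(\cdot|\omega)$ denote conditional differential entropy, averaged over $\omega$, and put
\[
 \Phi(a)=\Ent(a|\omega)-\frac12\sum_{i=1}^d\Ent(\sqrt2\,a_i|\omega).
\]
This functional does not change when $a$ is multiplied by a positive constant. The mean value property gives $\E\log\det P=d\,\E\log\tau_1$ and $\E\log J_i=2\,\E\log\tau_1$. Therefore
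\begin{equation}\label{zero}
 \Phi(\Gamma)=\tfrac12\E\log\det P-\tfrac14\sum_i\E\log J_i=0 .
\end{equation}

To obtain statements about an individual graph we shall need two independent sets of phases on the same graph, which we call \emph{copies}. From now on $\Omega$ records both. In the rest of this section vectors have $2p$ components, $p$ for each copy, so that $a\in\cL^{2p}$ and $a_i,u_i\in\mathbb C^{2p}$. Operators act on each component with the phases of its copy, quadratic forms are summed over the components, and the components of $\Gamma$ are conditionally independent. The definitions of a wave and of $\Phi$ are unchanged, and $\Phi(\Gamma)=0$ still holds.

\subsection{An entropy inequality}

For $a\in(\cL^{2p})^n$ let $\nu_a=\frac1n\sum_v\delta_{(\omega_v,a_v)}$. Suppose that random vectors $\psi^{(n)}$ satisfy
\begin{equation}\label{quasi}
 \|\psi^{(n)}\|^2\le C_0n,\qquad n^{-1}\|(I-U)\psi^{(n)}\|^2\to0\ \text{ in probability},
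\end{equation}
and that $\nu_{\psi^{(n)}}$ converges in distribution along a subsequence. Let $\nu$ be a point in the support of the limit law, and let $(\omega,\psi)$ have law $\nu$. By \eqref{match} it is a wave. We take $\Gamma$ independent of $\psi$ given $\omega$.

\begin{lemma}\label{entropy}
$\Phi(\psi+\sqrt t\,\Gamma)\ge0$ for every $t>0$.
\end{lemma}

\begin{proof}
By scaling we may take $t=1$. Fix $\zeta<1$. Let $\nu^\zeta$ be the law of $(\omega,\psi+\Gamma_\zeta)$, where $\Gamma_\zeta$ has covariance $P_\zeta$. For a weak neighbourhood $O$ of $\nu^\zeta$ and a large constant $C_1=C_1(\zeta)$ put
\[
 \mathcal B=\{a:\ \nu_a\in O,\ \|a\|^2\le C_1n\},\qquad
 I_n=\E\int_{\mathcal B}\prod_{\{h,\bar h\}}\gamma(u_h-\overline{u_{\bar h}})\,\mathrm da .
\]
Here $\gamma$ is the probability density on $\mathbb C^{2p}$ proportional to $\exp(-\zeta|u|^2/(1-\zeta^2))$. We estimate $I_n$ from both sides.

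\emph{Lower bound.} Given the graph and the phases, let $\mathbb Q$ be the centred Gaussian measure with covariance $\re F$. Its inverse covariance is the form
\[
 \|a\|_{\mathbb Q}^2=\frac{(1-\zeta)^2\|a\|^2+\zeta\|(I-U)a\|^2}{1-\zeta^2}.
\]
For fixed $j\ge1$, the quantity $n^{-1}\tr U^j$ converges in probability to its mean on the tree, which is zero. Hence $|\det(I-\zeta U)|=\e^{o(n)}$. By \eqref{match}, with probability tending to one the density of $\mathbb Q$ is at most $\e^{o(n)}(2\zeta)^{-pN}\prod\gamma(u_h-\overline{u_{\bar h}})$.

The block $\re F_{vv}$ is close to the continuous function $P_\zeta(\omega_v)$ whenever a large neighbourhood of $v$ is a tree. For a bounded continuous $\phi$ which is Lipschitz in $a$, the Gaussian Poincar\'e inequality shows that $\int\phi\,\mathrm d\nu_{a+\psi^{(n)}}$ has $\mathbb Q$-variance $O(1/n)$. Also $\int\|a\|^2\,\mathrm d\mathbb Q=O(n)$. Since $\nu_{\psi^{(n)}}$ lies in any given neighbourhood of $\nu$ with probability bounded below, we get $\mathbb Q(\mathcal B-\psi^{(n)})\ge1/2$ with probability bounded below. On this event the formula for a shifted Gaussian density and the Cauchy--Schwarz inequality give $\mathbb Q(\mathcal B)\ge\frac14\exp(-\|\psi^{(n)}\|_{\mathbb Q}^2)$. By \eqref{quasi},
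\begin{equation}\label{lower}
 \liminf n^{-1}\log I_n\ge pd\log(2\zeta)-C_0(1-\zeta).
\end{equation}

\emph{Upper bound.} We condition on neighbourhood types, a device from \cite{BC}. Fix $r$ and round the phases down to multiples of $2\pi2^{-r}$. Let $\beta_0(h)$ consist of the number of $h$ and the rounded phases at its vertex, and put
\[
 \beta_{j+1}(h)=\big(\beta_0(h),(\beta_j(\overline{h'}))_{h'\sim h}\big).
\]
The type of $h$ is $c(h)=(\beta_r(h),\beta_r(\bar h))$, and $\bar c$ denotes the reversed pair. The type $b(v)$ of a vertex is the list of the types of its half-edges. By induction on $j$, every pairing which joins each type $c$ to $\bar c$ reproduces the same $\beta_j$ for $j\le r$. Given the phases and the types, the pairing is therefore uniform among such pairings.

Under $\nu^\zeta$, let $f_b$ be the density of $a$ given the type of the root, and $g_c$ the density of $u_i$ given the type of its half-edge. These are finitely many bounded continuous functions. For $\epsilon>0$ put
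\[
 K_c(u,u')=\frac{\gamma(u-\overline{u'})}{\sqrt{(g_c(u)+\epsilon)(g_{\bar c}(u')+\epsilon)}} .
\]
This function is bounded and continuous, and $\iint K_c\,g_cg_{\bar c}\le1$ by the Cauchy--Schwarz inequality. Choose a finite partition of $\mathbb C^{2p}$ into cells with null boundaries, and majorants $K_c^*\ge K_c$ constant on products of cells, such that $\iint K_c^*g_cg_{\bar c}<\e^\epsilon$. Put $\tilde f_b=\e^{-\epsilon}f_b+(1-\e^{-\epsilon})f_*$, where $f_*$ is the density proportional to $\e^{-|a|}$. Then $\log\tilde f_b$ grows at most linearly. If $O$ is small enough, every $a\in\mathcal B$ has the following properties:
\begin{itemize}
\item[(a)] $n^{-1}\sum_v\log\tilde f_{b(v)}(a_v)\ge-\Ent(a|b)-2\epsilon$;
\item[(b)] $n^{-1}\sum_h\log(g_{c(h)}(u_h)+\epsilon)\le\sum_i\E\log(g_c(u_i)+\epsilon)+\epsilon$;
\item[(c)] for each $c$, the average of $K_c^*(u_h,u_{h'})$ over all $h$ of type $c$ and $h'$ of type $\bar c$ is at most $\e^\epsilon$.
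\end{itemize}
The right-hand sides refer to $\nu^\zeta$. These conditions involve the pairing only through the types. We enlarge $\mathcal B$ to the set which they define, and condition on the phases and the types.

By (a) this set has volume at most $\exp n(\Ent(a|b)+2\epsilon)$. For a fixed $a$ in it,
\[
 \prod_{\{h,\bar h\}}\gamma(u_h-\overline{u_{\bar h}})\le\prod_h(g_{c(h)}(u_h)+\epsilon)^{1/2}\prod_{\{h,\bar h\}}K^*_{c(h)}(u_h,u_{\bar h}).
\]
The first product is bounded by (b). To average the second, generate the pairing by listing the half-edges of each type in random order and matching the lists of $c$ and $\bar c$, or consecutive entries if $c=\bar c$. The resulting lists of cells are independent samples from their empirical distributions, conditioned on having exactly these distributions. The condition has probability at least $(N+1)^{-C}$, see \cite[Sec.~11.1]{CTh}. By (c) the average of the second product is thus at most $(N+1)^C\e^{\epsilon N/2}$.

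Comparing with \eqref{lower} and letting $\epsilon\to0$, we obtain
\[
 pd\log(2\zeta)-C_0(1-\zeta)\le\Ent(a|b)-\frac12\sum_i\Ent(u_i|c).
\]
Now $\Ent(u_i|c)\ge\Ent(a_i|\omega)$. As $r\to\infty$ the $\sigma$-algebras of the types increase to that of $\omega$, so $\Ent(a|b)\to\Ent(a|\omega)$. Hence
\[
 \Phi(\psi+\Gamma_\zeta)\ge pd\log\zeta-C_0(1-\zeta).
\]
Finally let $\zeta\to1$. For fixed $\omega$ the entropies are continuous functions of the positive definite covariance of the added Gaussian vector. Their moduli are at most $C\log(2+\E(|\psi|^2|\omega)+\|P_\zeta\|+\|P_\zeta^{-1}\|)$. By \eqref{poisson} and Lemma~\ref{tree} this bound is uniformly integrable, and $P_\zeta\to P$ in probability.
\end{proof}

\subsection{The case of equality}

\begin{proposition}\label{gauss}
Given $\omega$, the vector $\psi$ is centred Gaussian with covariance $(P^1\otimes s^1)\oplus(P^2\otimes s^2)$. Here the upper index labels the copies, and the $p\times p$ matrices $s^1,s^2\ge0$ depend on $\nu$ only.
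\end{proposition}

\begin{proof}
Put $a=\psi+\sqrt t\,\Gamma$ and
\[
 \mathsf m=\E(\Gamma|a,\omega),\qquad \mathsf m_i'=\E(\Gamma_i|a_i,\omega)=\E(\mathsf m_i|a_i,\omega).
\]
If $f$ is the density of $a$ given $\omega$, then $\mathsf m=-\sqrt t\,P\nabla\log f$. De Bruijn's identity \cite[Sec.~17.7]{CTh} and \eqref{edgeform} give
\[
 \frac{\mathrm d}{\mathrm dt}\Ent(a|\omega)=\frac1{2t}\sum_i\E Q_{\rho_i}(\mathsf m_i),\qquad
 \frac{\mathrm d}{\mathrm dt}\Ent(a_i|\omega)=\frac1{2t}\E\big[Q_{\rho_i}(\mathsf m_i')+Q_{\tilde\rho_i}(\overline{\mathsf m_i'})\big].
\]
Since $\psi$ and $\Gamma$ are waves, the two terms in the last bracket contribute equally to the sum over $i$. Thus
\[
 \frac{\mathrm d}{\mathrm dt}\Phi(a)=\frac1{2t}\sum_i\E Q_{\rho_i}(\mathsf m_i-\mathsf m_i')\ge0 .
\]
As $t\to\infty$ we have $\Phi(a)=\Phi(\psi/\sqrt t+\Gamma)\to0$ by \eqref{zero}. Lemma~\ref{entropy} therefore forces $\Phi(a)\equiv0$. Fix $t$ at which the derivative vanishes. For almost every $\omega$, the smooth function $\mathsf m_i(a)$ then equals $\mathsf m_i'(a_i)$ everywhere.

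Let $\mathcal A(a)$ be the transposed derivative of $\mathsf m$. It acts on real linear functionals of $a$, and is self-adjoint for the scalar product given by the covariance of $\Gamma$. It preserves the space $\mathcal E_i$ of functionals of $a_i$. As $d\ge3$, the intersection $\mathcal E_0=\mathcal E_1\cap\mathcal E_2$ is the space of functionals of $\re a_i$, and it is preserved too. The restriction of $\mathcal A$ to $\mathcal E_i$ is determined by $\mathsf m_i'$, which is the same function seen from either end of the edge. Hence it also preserves the space $\mathcal E_0'$ of functionals of $\re(\e^{\ii\theta}\bar a_i)$, where $\theta$ is the phase of the edge. On $\mathcal E_i$, therefore, $\mathcal A$ commutes with the orthogonal projections $\Pi,\Pi'$ onto $\mathcal E_0,\mathcal E_0'$.

On the part of $\mathcal E_0$ belonging to one copy, $\Pi\Pi'\Pi$ is a scalar, the squared correlation of $\re\Gamma_i$ and $\re(\e^{\ii\theta}\bar\Gamma_i)$. With the other edge phases fixed, this is a real analytic function of $\theta$, equal to one at $0$ and smaller at $\pi/2$. Its law has no atoms, so almost surely the values for the two copies are distinct and lie in $(0,1)$. It follows that $\mathcal A$ acts on $\mathcal E_0$ by a matrix $\lambda=\lambda^1\oplus\lambda^2$ in the component index. Since $\mathcal E_i=\mathcal E_0+\Pi'\mathcal E_0$, it acts by the same matrix on each $\mathcal E_i$, and hence everywhere.

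In coordinates in which $P^1$ and $P^2$ are the identity this reads
\[
 -\sqrt t\,\partial_{\alpha j}\partial_{\beta k}\log f=\delta_{\alpha\beta}\lambda_{jk}(a),\qquad \alpha,\beta\le d,\quad j,k\le2p.
\]
Choosing $\alpha\ne\beta$ we get $\partial_{\beta l}\lambda_{jk}=-\sqrt t\,\partial_{\alpha j}\partial_{\alpha k}\partial_{\beta l}\log f=0$. Thus $a$, and with it $\psi$, is conditionally Gaussian with covariance of the stated form. By the wave property $s^1,s^2$ do not change when the root is moved. They are then constant, because distant parts of the tree are independent.

It remains to consider the mean. Each component of $\E(\psi_i|\omega)$ is a fixed vector of the unitary operator which $U$ induces in $L^2(\Omega\times\{1,\dots,d\})$. Shifting all phases by $\alpha$ shows that this operator is unitarily equivalent to its multiple by $\e^{2\ii\alpha}$, for every $\alpha$. In a separable space such an operator has no eigenvectors, so the mean vanishes.
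\end{proof}

\section{The general case}

\subsection{The Green function on the scale of the level spacing}

For each copy choose an orthogonal eigenbasis in $\cL^n$, uniformly at random within each eigenspace, and write
\[
 U\psi_j=\e^{-2\pi\ii x_j/N}\psi_j,\qquad\|\psi_j\|^2=N,\qquad|x_1|\le|x_2|\le\dots\le N/2 .
\]
The block $F_{AA}$ at $\zeta=\e^{2\pi\ii w/N}$ is
\[
 F_A(w)=\frac\ii N\sum_j\cot\frac{\pi(w-x_j)}N\,\psi_j(A)\psi_j(A)^T .
\]
A common shift of the phases translates the $x_j$ modulo $N$ and keeps the eigenvectors. Hence both $\sum\delta_{x_j}$ and $\sum|\psi_j(h)|^2\delta_{x_j}$ have Lebesgue mean measure, and
\begin{equation}\label{tail}
 \E\sum_{|x_j|>K}\frac{1+|\psi_j(A)|^2}{x_j^2}\le\frac CK .
\end{equation}

Take any subsequence along which the following converge jointly in distribution, for both copies and all values of the indices: $x_j\in\mathbb R\cup\{\infty\}$, $\omega_v$, $\psi_j(v)$, $F_A(\ii)$, and the empirical measures of the first $p$ eigenvectors of the two copies. Tightness follows from the normalization and \eqref{frac}. We keep the same symbols for the limits. The matrices $X_0,F_0,P$ now denote the direct sums of \eqref{F0} over $\omega_1,\dots,\omega_m$.

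\begin{proposition}\label{micro}
In the limit the $x_j$ form a ${\rm Sine}_1$ process, and the $\xi_j=P^{-1/2}\psi_j(A)$ are independent standard Gaussian vectors. The three objects $(x_j)$, $(\xi_j)$ and $F_0$ are independent, the two copies are independent, and
\begin{equation}\label{Flimit}
 F_A(w)=\ii\im F_0+P^{1/2}\cF_D(w)P^{1/2}.
\end{equation}
Moreover, $N^{-1}\max_h|\psi_j(h)|^2\to0$ in probability for each $j$.
\end{proposition}

\begin{proof}
By \eqref{tail} we may pass to the limit term by term, obtaining
\begin{align*}
 F_A(w)-F_A(\ii t)&=\frac\ii\pi\sum_j\Big(\frac1{w-x_j}-\frac1{\ii t-x_j}\Big)\psi_j(A)\psi_j(A)^T,\\
 \re F_A(\ii t)&=\frac1\pi\sum_j\frac t{x_j^2+t^2}\,\psi_j(A)\psi_j(A)^T .
\end{align*}
The mean measure of the limit points is at most Lebesgue measure, so any fixed real $w$ is allowed here. Proposition~\ref{local} and Fatou's lemma show that
\begin{equation}\label{atinfty}
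 F_A(\ii t)\to F_0\quad\text{in probability as }t\to\infty.
\end{equation}
As $P>0$, infinitely many $x_j$ are finite, and hence all of them are.

\emph{The eigenvectors.} The first $p$ eigenvectors thus satisfy \eqref{quasi}, and Proposition~\ref{gauss} applies. By the symmetry between the vertices, the data at $v=1,2,\dots$ are independent samples from the limiting empirical measure, given this measure and the points of both copies. Consider the matrix $s$ of one copy. Orthogonality, Fatou's lemma and $\E\tr P=d$ for one vertex give $s\le I$.

The random measure $\sum_j|\psi_j(1)|^2\delta_{x_j}$, formed at the vertex $1$, is a limit of translation-invariant ones. Its mean is therefore a multiple $\beta$ of Lebesgue measure, where $\beta=\E\tr\re F_{\{1\}}(\ii t)$ for all $t$. By \eqref{atinfty} and Fatou's lemma, $\beta\ge d$. The same mean measure equals $d\,\E\sum s_{jj}\delta_{x_j}$. Hence $s_{jj}=1$, and so $s=I$.

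Consequently, the $\xi_j$ of both copies, the trees $\omega_v$, and the pair of point processes are mutually independent, and the $\xi_j$ are standard Gaussian. No part of the second moment of the empirical measures is lost in the limit, which gives the last assertion. By \eqref{atinfty}, the limit \eqref{calF} exists for our points and \eqref{Flimit} holds. It remains to show that the two point processes are independent ${\rm Sine}_1$ processes.

\emph{Unitary invariance.} Let $m\ge2$ and put
\[
 W=\frac{\cF_D(0)-I}{\cF_D(0)+I},\qquad X=\frac{F_A(0)-I}{F_A(0)+I}
\]
for the first copy. Let $W'$ be the matrix $W$ of the second copy. These are symmetric unitary matrices, and $(W,W')$ is independent of $X_0$. Let $\mathcal G$ be the closed group of unitary $g$ for which $(gWg^T,W')$ has the law of $(W,W')$. Since the $\xi_j$ are Gaussian, $\mathcal G$ contains the orthogonal group $O(D)$.

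By \eqref{Flimit}, $W=P^{-1/2}(F_A(0)-F_0)(F_A(0)+F_0^*)^{-1}P^{1/2}$. Using \eqref{Pform} we rewrite this as
\[
 W=V\Theta V^T,\qquad V=P^{-1/2}(I-X_0)^{-1},\qquad\Theta=(X-X_0)(I-X_0^*X)^{-1}(I-X_0^*X_0),
\]
where $V^*V=(I-X_0X_0^*)^{-1}$. Now add $\alpha$ to the $d$ phases of the first copy at the vertex $1$, and let $E_\alpha=\e^{\ii\alpha}I_d\oplus I_{D-d}$. At finite $n$ we have $X=R_A\Sigma_A$, and this matrix changes to $E_\alpha XE_\alpha$. The limit law is thus invariant under
\[
 (X_0,X,W')\mapsto(E_\alpha X_0E_\alpha,\,E_\alpha XE_\alpha,\,W').
\]
Under this map $\Theta$ becomes $E_\alpha\Theta E_\alpha$. Hence $W$ becomes $g_\alpha Wg_\alpha^T$, where
\[
 g_\alpha=V(E_\alpha X_0E_\alpha)\,E_\alpha\,V(X_0)^{-1}.
\]
The formula for $V^*V$ shows that $g_\alpha$ is unitary. By the independence of $X_0$, we have $g_\alpha\in\mathcal G$ for almost every $X_0$, first for all rational $\alpha$ and then by continuity for all $\alpha$. Fix such an $X_0$.

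The smooth loop $g_\alpha$, $0\le\alpha\le2\pi$, is the identity outside the first $d\times d$ block. Its determinant has winding number $d$, because $\det P>0$ and $\det(I-E_\alpha X_0E_\alpha)$ does not wind, $X_0$ being a strict contraction. Some $g_\alpha^{-1}\dot g_\alpha$ therefore has nonzero trace. Removing its real antisymmetric part, we find in the Lie algebra of $\mathcal G$ an element $\ii H$, where $H$ is real symmetric, not scalar, and $\tr H\ne0$. Averaging it over $O(D)$ gives the imaginary scalars. Since $O(D)$ acts irreducibly on traceless symmetric matrices, the Lie algebra contains all imaginary symmetric matrices. Hence $\mathcal G$ is the full unitary group, and $W$ has the law ${\rm COE}(D)$ and is independent of $W'$.

\emph{The eigenvalues.} We recover the points from $W$ as $D\to\infty$, in the spirit of \cite{Br,BO}. Since $\sum x_j^{-2}<\infty$, separating the conditional mean in \eqref{calF} gives
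\[
 \frac\ii D\,\frac{I+W}{I-W}=\frac\ii D\cF_D(0)=\frac{c_0}DI+\sum_j\frac{\xi_j\xi_j^T-I}{\pi Dx_j},
\]
where the finite random number $c_0$ does not depend on $D$. Given the points, the terms with $j>p$ have mean square Hilbert--Schmidt norm at most $\sum_{j>p}x_j^{-2}$. The vectors $\xi_j/\sqrt D$, $j\le p$, become orthonormal as $D\to\infty$. Away from zero the eigenvalues of this matrix thus converge in probability to the numbers $1/(\pi x_j)$. On the other hand they are $D^{-1}\cot(\pi y/D)$, where $\e^{-2\pi\ii y/D}$ runs over the eigenvalues of $W$. So the $x_j$ are the limit of the rescaled eigenangles of $W$. The same applies to $W'$, which completes the proof.
\end{proof}

\subsection{The secular function}\label{secular}

With the limit objects of Proposition~\ref{micro} define the random entire function
\[
 \Xi(w,\cC)=\prod_j\Big[\Big(1-\frac{1+\ii w}{1+\ii x_j}\Big)\exp\frac{1+\ii w}{1+\ii x_j}\Big]\ \det\Big(I+\tfrac12\big(F_A(w)-I\big)(I-\cC)\Big).
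\]
The poles of the determinant are at most simple and are cancelled by the product.

\begin{theorem}\label{general}
There are zero-free entire functions $\mathcal N_{n,k}(w)$, independent of $\cC$, such that
\[
 \Xi_n(w,\cC)=\mathcal N_{n,k}(w)\,\mathcal D(k+w\Delta,\cC),
\]
as an entire function of $(w,\cC)$, has the limit statistics of $\Xi$.
\end{theorem}

\begin{proof}
Let $L=\diag(l_h)$, $U=U(k)$ and $\epsilon^2=2\pi/N$. Let $\iota:\mathbb C^D\to\mathbb C^N$ be the inclusion of the marked half-edges. Put
\[
 \mathcal R=(\e^{\epsilon^2}-U)^{-1},\qquad B(w)=\epsilon^{-2}\big(\e^{-\ii w\Delta L}-\e^{\epsilon^2}\big)=-\big(I+\ii wL/\bar l\,\big)+O(1/N).
\]
Up to a zero-free factor independent of $\cC$, the function $\mathcal D(k+w\Delta,\cC)$ equals
\[
 \det\big(I+\epsilon^2\mathcal RB+\mathcal RU\iota(I-\cC)\iota^*\big)=\det(I+\mathbf K\mathbf B),
\]
where
\[
 \mathbf K=\begin{pmatrix}\epsilon^2\mathcal R&\epsilon\mathcal RU\iota\\ \epsilon\iota^*\mathcal R&\iota^*\mathcal RU\iota\end{pmatrix},\qquad
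 \mathbf B=\begin{pmatrix}B(w)&0\\0&I-\cC\end{pmatrix}.
\]
This is the identity $\det(I+M_1M_2)=\det(I+M_2M_1)$. We define
\[
 \Xi_n=\e^{-\epsilon^2\tr\mathcal RB}\det(I+\mathbf K\mathbf B)=\e^{\tr\iota^*\mathcal RU\iota(I-\cC)}\,{\det}_2(I+\mathbf K\mathbf B).
\]
Here ${\det}_2(I+M)=\e^{-\tr M}\det(I+M)$ is the regularized determinant. It extends to Hilbert--Schmidt operators and is Lipschitz on bounded sets of them \cite[Ch.~9]{Si}. The function $\Xi_n$ depends on $k$ only through the edge phases, and does so continuously. The average over $k$ is therefore an average over uniform phases, which are independent of the lengths.

Pass to a subsequence as before, realized so that the convergence is almost sure, and use the basis $\psi_j/\sqrt N$. By \eqref{tail}, $\mathbf K$ converges in probability in Hilbert--Schmidt norm on $\ell^2\oplus\mathbb C^D$. The diagonal blocks of the limit are $\diag(1+\ii x_j)^{-1}$ and $\frac12(F_A(\ii)-I)$. The off-diagonal blocks have the vectors $(2\pi)^{-1/2}(1+\ii x_j)^{-1}\psi_j(A)$ as their rows and columns.

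Given the graph and the eigenvectors, $N^{-1}\langle\psi_i,L\psi_j\rangle$ has mean $\bar l\delta_{ij}$. Its variance is at most $CN^{-1}\max_h|\psi_j(h)|^2$, which tends to zero by Proposition~\ref{micro}. Thus $B(w)$ is bounded and converges entrywise to $-(1+\ii w)I$, locally uniformly in $w$. If $\mathbf K$ is truncated to finitely many rows and columns, the determinant involves only finitely many entries of $\mathbf B$, and the truncation error is uniformly small. Hence $\Xi_n$ converges locally uniformly. Taking the Schur complement of the first block identifies the limit as $\Xi$.

This applies to both copies at once, and their limits are independent. For a bounded continuous $\phi$, the average of $\phi(\Xi_n)$ over the phases is a function of the metric graph. We have shown that its mean tends to $\E\phi(\Xi)$ and its mean square to $(\E\phi(\Xi))^2$. It therefore converges to $\E\phi(\Xi)$ in probability.
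\end{proof}

\section{Resonances and their trajectories}

\subsection{Leads with Kirchhoff coupling}

\begin{proof}[Proof of Theorem~\ref{main}]
At the root of a tree we have $a_i=\rho_ib_i$, that is, $b_i-a_i=Y(\rho_i)(a_i+b_i)$. The computation leading to \eqref{smat} then gives
\[
 d^{-1}\chi^TF_0\chi=\big(Y(\rho_1)+\dots+Y(\rho_d)\big)^{-1}=z_v .
\]
The columns of $d^{-1/2}P^{1/2}\chi_A$ are orthogonal, with squared norms $\re z_v$. By \eqref{Flimit}, $d^{-1}\chi_A^TF_A(w)\chi_A$ is thus the function $\cZ_z(w)$. For $\cC$ given by \eqref{kirch},
\[
 \Xi(w,\cC)=\Big(\frac d{d+1}\Big)^m\,\Xi(w,I)\det(I+\cZ_z(w)).
\]
At $x_j$ the function $\cZ_z$ has a pole whose residue is a multiple of $yy^T$, with a real vector $y\ne0$. Its regular part $\cZ'$ at this point is anti-Hermitian, so $\re y^T(I+\cZ')^{-1}y>0$. The determinant therefore has a simple pole at each $x_j$, and the zeros of $\Xi(\cdot,\cC)$ are exactly the resonances of $\mathcal S_z$.

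By Hurwitz's theorem the zeros depend continuously on a nonzero entire function. The matrix block in \eqref{smat} is determined by the derivative of $\Xi_n(w,\cC)/\Xi_n(w,I)$ in $\cC$ at $\cC=I$, and $F_A(w)$ is determined by $\Xi$ in the same way. For a fixed real $w$ the denominators are almost surely nonzero. Claim (i) now follows from Theorem~\ref{general} and the continuous mapping theorem.

To prove (ii), note that $\rho_h\neq0$ with positive probability, because $\rho_h^{(1)}\ne0$. Hence with positive probability $\rho_1\ne0$ and $\sum_{j\ge2}Y(\rho_j)$ is not real. As the argument of $\rho_1$ varies, $1/z_v$ then describes a circle with nonreal centre, while the level sets of $T_v$ are circles with real centres. So the law of $T_v$ has a nonatomic part. The mean value property gives $\E\frac{z_v-1}{z_v+1}=\frac{1-d}{1+d}$, and Jensen's inequality gives $\E T_v<4d/(d+1)^2$.

The function $\det\mathcal S_z$ is a meromorphic inner function in the upper halfplane, and its zeros are the conjugates of the resonances. By \eqref{atinfty},
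\[
 |\det\mathcal S_z(\ii t)|^2\to\prod_v(1-T_v)\quad\text{in probability.}
\]
Where this limit is positive there is no exponential factor, so $\det\mathcal S_z$ is a Blaschke product and the limit is determined by the resonances. It is a positive constant for deterministic $z_v\ne1$, whereas in our case its law has a nonatomic part.
\end{proof}

\subsection{General couplings and perturbed lengths}

We return to the question studied in \cite{EL}. Attach any finite number of leads to the marked vertices and impose there any fixed self-adjoint coupling. The vertex scattering matrices are rational functions of $k$ which are unitary for real $k$. Hence the matrix $\cC(k)$ has a limit $\cC_\infty$ as $k\to\infty$, and $\|\cC_\infty\|\le1$. For $\varepsilon\in\mathbb R^D$ lengthen the edge containing the marked half-edge $h$ by $\varepsilon_h/k$. This is a change of the order of a wavelength, so it is not a small perturbation of the poles. Denote the resulting resonances by $k_j(\varepsilon)$.

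\begin{theorem}\label{traj}
The map $\varepsilon\mapsto\sum_j\delta_{(k_j(\varepsilon)-k)/\Delta}$ has, in the topology of locally uniform convergence, the limit statistics of the map which assigns to $\varepsilon$ the zeros of $\Xi(\cdot,\cC_\varepsilon)$, where
\[
 \cC_\varepsilon=\Sigma_A\,\e^{\ii\diag\varepsilon}\,\Sigma_A\,\cC_\infty\,\e^{\ii\diag\varepsilon}.
\]
\end{theorem}

\begin{proof}
The change of lengths multiplies $\Lambda(k+w\Delta)$ from both sides by $\exp(\ii(1+w\Delta/k)\diag\varepsilon)$. The rescaled resonances are thus the zeros of $\Xi_n(w,\cC_\varepsilon+O(1/k))$. The error is locally uniform in $(w,\varepsilon)$ and does not affect the average over $k$. For $\im w>0$ we have $\re F_A(w)>0$, and $\|\cC_\varepsilon\|\le1$, so $\Xi(w,\cC_\varepsilon)\ne0$. The same holds for $\Xi_n$, since $\|U(k+w\Delta)\|<1$ there. None of these functions vanishes identically, and the claim follows from Theorem~\ref{general} and Hurwitz's theorem.
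\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ASW} M. Aizenman, R. Sims, S. Warzel, Absolutely continuous spectra of quantum tree graphs with weak disorder, \emph{Commun. Math. Phys.} \textbf{264} (2006) 371.
\bibitem{BS} \'A. Backhausz, B. Szegedy, On the almost eigenvectors of random regular graphs, \emph{Ann. Probab.} \textbf{47} (2019) 1677.
\bibitem{BGa} F. Barra, P. Gaspard, On the level spacing distribution in quantum graphs, \emph{J. Stat. Phys.} \textbf{101} (2000) 283.
\bibitem{BGn} G. Berkolaiko, S. Gnutzmann, Quantum graph models of quantum chaos: an introduction and some recent applications, arXiv:2604.12690.
\bibitem{BK} G. Berkolaiko, P. Kuchment, \emph{Introduction to Quantum Graphs}, AMS, 2013.
\bibitem{BC} C. Bordenave, P. Caputo, Large deviations of empirical neighborhood distribution in sparse random graphs, \emph{Probab. Theory Relat. Fields} \textbf{163} (2015) 149.
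\bibitem{BO} A. Borodin, G. Olshanski, Infinite random matrices and ergodic measures, \emph{Commun. Math. Phys.} \textbf{223} (2001) 87.
\bibitem{Br} P.W. Brouwer, Generalized circular ensemble of scattering matrices for a chaotic cavity with nonideal leads, \emph{Phys. Rev. B} \textbf{51} (1995) 16878.
\bibitem{CT} Y. Colin de Verdi\`ere, F. Truc, Topological resonances on quantum graphs, \emph{Ann. Henri Poincar\'e} \textbf{19} (2018) 1419.
\bibitem{CTh} T.M. Cover, J.A. Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.
\bibitem{DP} E.B. Davies, A. Pushnitski, Non-Weyl resonance asymptotics for quantum graphs, \emph{Anal. PDE} \textbf{4} (2011) 729.
\bibitem{DM} A. Dembo, T. McKenzie, The Gaussian wave for graphs of finite cone type, arXiv:2603.04386.
\bibitem{EL} P. Exner, J. Lipovsk\'y, Resonances from perturbations of quantum graphs with rationally related edges, \emph{J. Phys. A} \textbf{43} (2010) 105301.
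\bibitem{FHS} R. Froese, D. Hasler, W. Spitzer, Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem, \emph{Commun. Math. Phys.} \textbf{269} (2007) 239.
\bibitem{FSa} Y.V. Fyodorov, D.V. Savin, Random matrix theory for chaotic wave scattering and transport, arXiv:2606.10957.
\bibitem{FSo} Y.V. Fyodorov, H.-J. Sommers, Statistics of resonance poles, phase shifts and time delays in quantum chaotic scattering, \emph{J. Math. Phys.} \textbf{38} (1997) 1918; H.-J. Sommers, Y.V. Fyodorov, M. Titov, \emph{J. Phys. A} \textbf{32} (1999) L77.
\bibitem{GSS} S. Gnutzmann, H. Schanz, U. Smilansky, Topological resonances in scattering on networks (graphs), \emph{Phys. Rev. Lett.} \textbf{110} (2013) 094101.
\bibitem{HAO} J.A. Hart, T.M. Antonsen, E. Ott, Effect of short ray trajectories on the scattering statistics of wave chaotic systems, \emph{Phys. Rev. E} \textbf{80} (2009) 041109.
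\bibitem{HHW} Y. He, J. Huang, X. Wang, Bulk universality of random regular graphs, arXiv:2610.08127.
\bibitem{In} M. Ingremeau, Scattering resonances of large weakly open quantum graphs, \emph{Pure Appl. Anal.} \textbf{4} (2022) 49.
\bibitem{KSt} R. Killip, M. Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles, \emph{Duke Math. J.} \textbf{146} (2009) 361.
\bibitem{KSch} T. Kottos, H. Schanz, Statistical properties of resonance widths for open quantum graphs, arXiv:nlin/0301021.
\bibitem{KS} T. Kottos, U. Smilansky, Chaotic scattering on graphs, \emph{Phys. Rev. Lett.} \textbf{85} (2000) 968; Quantum graphs: a simple model for chaotic scattering, \emph{J. Phys. A} \textbf{36} (2003) 3501.
\bibitem{LZ} M. Lee, M. Zworski, A Fermi golden rule for quantum graphs, \emph{J. Math. Phys.} \textbf{57} (2016) 092101.
\bibitem{MO} A. Maltsev, M. Osman, Mesoscopic linear statistics for two ensembles of quantum graphs, arXiv:2607.02356.
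\bibitem{OA1} OpenAI, GOE bulk universality for fixed-degree random regular graphs, preprint (2026), github.com/openai/math.
\bibitem{OA2} OpenAI, Fixed-energy universality for weak Anderson disorder on random regular graphs, preprint (2026), github.com/openai/math.
\bibitem{PW} Z. Pluha\v r, H.A. Weidenm\"uller, Universal chaotic scattering on quantum graphs, \emph{Phys. Rev. Lett.} \textbf{110} (2013) 034101.
\bibitem{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., AMS, 2005.
\bibitem{VWZ} J.J.M. Verbaarschot, H.A. Weidenm\"uller, M.R. Zirnbauer, Grassmann integration in stochastic quantum physics: the case of compound-nucleus scattering, \emph{Phys. Rep.} \textbf{129} (1985) 367.
\bibitem{Wo} N.C. Wormald, Models of random regular graphs, in \emph{Surveys in Combinatorics 1999}, Cambridge Univ. Press, 239.
\bibitem{ZAO} X. Zheng, T.M. Antonsen, E. Ott, Statistics of impedance and scattering matrices of chaotic microwave cavities with multiple ports, \emph{Electromagnetics} \textbf{26} (2006) 37.
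\end{thebibliography}

\end{document}
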